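# Circles in the Spectrum of Tilings of the Plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove two results on inflation tilings with complete rotational symmetry. First, Radin's conditions for unique ergodicity force the spectrum to vanish, away from the origin, on every set of finite length, and in particular on every circle. Second, the spectrum of the pinwheel system is carried by circles whose radii form a set of Hausdorff dimension zero. Thus the first result is optimal in dimension, and the pinwheel diffraction has neither sharp rings nor an absolutely continuous part.

---

Identify the plane with $\mathbb C$ and fix a finite set $S=\{P_j\}$ of prototiles, each a closed topological disk. A tile is a prototile moved by an orientation-preserving congruence. The index $j$ is its type, and the rotation part of the congruence is its orientation. An inflation rule with factor $\lambda>1$ dissects each $\lambda P_j$ into tiles. Expanding by $\lambda$ and then dissecting defines a map $F$ on collections of tiles. An *$n$-supertile* is a congruent copy of some $F^n(P_j)$, and $X=X^F(S)$ is the space of tilings each finite part of which lies in a supertile.

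The main example is Conway's pinwheel rule, with $\lambda=\sqrt5$. Its prototiles are the triangle $P$ with vertices $0,2,2+i$ and its mirror image. With $\omega=2-i$, the triangle $P$ is dissected into its images under
$$h_1z=\frac{\bar z}{\omega},\quad h_2z=\frac{4-z}{\omega},\quad h_3z=1+\frac z\omega,\quad h_4z=1+\frac{\bar z}\omega,\quad h_5z=2+\frac{i\bar z}\omega. \tag{1}$$

Given a translation invariant probability measure $\mu$ on $X$, translations act on $L^2(\mu)$ by $U_xf(T)=f(T-x)$. Put $e(t)=e^{2\pi it}$ and write $U_x=\int e(k\cdot x)\,dE(k)$. Our subject is the projection-valued measure $E$, or equivalently the spectral measures $\sigma_f(B)=\|E(B)f\|^2$.

Radin [15, 17] gave conditions, recalled below, under which $\mu$ is unique. The spectrum is then rotation invariant, and so has no point masses except at the origin. Moody, Postnikoff and Strungaru [14] and Frettlöh [9] proved the corresponding symmetry of the diffraction. Symmetry does not determine how the spectrum is distributed in the radial direction. For the pinwheel, approximate calculations suggested sharp rings, as in the powder diffraction of a square lattice, possibly with an absolutely continuous background [3, 11]. Grimm asked for the positions and intensities of the rings, and whether there is an absolutely continuous component [1, Problems 2.3.1 and 2.3.2]. The radial type is still described as unknown in [13].

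Our first result adds no hypothesis to Radin's theorem and strengthens its spectral conclusion from points to all sets of finite length. Our second shows that the pinwheel spectrum nevertheless lives on a set of dimension one. Together they answer both of Grimm's questions.

Here are the precise statements. We keep the standing assumptions of [15]:

- the space of tilings is nonempty;
- in these tilings a tile can be surrounded in only finitely many ways, up to congruence;
- the fraction of $tP_j$ within distance 1 of its boundary tends to $0$ as $t\to\infty$.

The space $X$ has its usual compact topology, in which two tilings are close if they nearly agree on a large disk about the origin. Radin's conditions are that, for some $q\ge1$:

(a) every $F^q(P_j)$ contains tiles of all types;

(b) some $F^q(P_j)$ contains two tiles of the same type whose relative rotation $\zeta$ is not a root of unity.

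The pinwheel satisfies them. We use, without reproving it, Radin's theorem that they make $(X,\mathbb R^2)$ uniquely ergodic [15, Theorem 1].

**Theorem 1.** *Assume (a) and (b). Then $E(B)=0$ for every Borel set $B\subset\mathbb R^2\setminus\{0\}$ of finite one-dimensional Hausdorff measure. In particular no circle $|k|=r>0$ carries spectral mass.*

**Theorem 2.** *For the pinwheel system there is a Borel set $Z\subset[0,\infty)$ of Hausdorff dimension zero such that $E(\{k:|k|\in Z\})$ is the identity.*

The set $\{|k|\in Z\}$ has dimension one and area zero. So "one-dimensional" in Theorem 1 cannot be replaced by "$s$-dimensional" for any $s>1$.

Both theorems pass to Radin's matching-rule system $X(\widetilde S)$, which is uniquely ergodic and metrically conjugate to the pinwheel [15, Theorem 2; 16]. They also pass to diffraction. Put a point scatterer at a fixed position in each pinwheel tile, with a weight depending on its type, and let $\widehat\eta$ be the diffraction measure. By Dworkin's identity [8, 5], $|\widehat\varphi|^2\widehat\eta$ is a spectral measure $\sigma_f$ for every $\varphi\in C_c(\mathbb R^2)$. Hence $\widehat\eta$ vanishes wherever $E$ does, and we obtain the following.

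**Corollary.** *On the orthogonal complement of the constants, the pinwheel system and $X(\widetilde S)$ have purely singular continuous spectrum. Apart from a possible atom at the origin, the pinwheel diffraction is purely singular continuous and gives every circle mass zero.*

We turn to the proofs, beginning with some tools common to both. The letter $C$ denotes constants that may depend on the rule and on the function $f$ and radius $r$ under discussion. We write $d\alpha$ for normalized length on the unit circle.

By (a), each finite part of $T\in X$ lies in supertiles of arbitrarily high level. A diagonal argument then partitions $T$ into $n$-supertiles, for any given $n$. Theorem 1 will not require the partition to be unique.

There is $\delta>0$ such that the points of an $n$-supertile within distance $t$ of its boundary have relative area at most
$$C(t\lambda^{-n})^\delta. \tag{2}$$
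Indeed, for some $l$ every $F^l(P_j)$ has a tile not touching its boundary. So the tiles of $F^{lm}(P_j)$ touching the boundary have relative area exponentially small in $m$. Cover their unit neighborhoods by disks of bounded radius and rescale to get (2).

Call a Borel function $f$ on $X$ *local* if $|f|\le1$ and $f(T)$ depends only on the tiles meeting a fixed disk $|x|\le R_0$. Local functions span a dense subspace of $L^2(\mu)$. Since $\mu$ is unique it is rotation invariant. Expanding in Fourier series under rotations, we see that the local functions satisfying
$$f(\alpha T)=\alpha^mf(T)\quad(|\alpha|=1)\qquad\text{for some }m\in\mathbb Z \tag{3}$$
still span a dense subspace. Countably many of them suffice. It is therefore enough to prove each theorem for the measure $\sigma=\sigma_f$ of one such $f$, with $\|f\|\neq0$, which we now fix. By (3), $\sigma$ is rotation invariant.

Let $\gamma_L(x)=L^{-2}e^{-\pi|x|^2/L^2}$ and $A_L=\int\gamma_L(x)U_x\,dx$. Define
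$$V_L(T,k)=\int f(T-x)\sqrt{\gamma_L(x)}\,e(-k\cdot x)\,dx,\qquad I_L=|V_L|^2 .$$
Thus $I_L$ is the intensity scattered from a window of size $L$. The function $V_L(\cdot,k)$ has spectral measure $\gamma_{1/(2L)}(\xi-k)\,d\sigma(\xi)$. This and Plancherel's theorem give
$$\int I_L(T,k)\,dk\le1,\qquad \int I_L(T,k)\,d\mu(T)=(\sigma*\gamma_{1/(2L)})(k). \tag{4}$$
Expanding the square,
$$I_L(T,k)=\iint f(T-x-\tfrac y2)\overline{f(T-x+\tfrac y2)}\;\gamma_L(x)\,e^{-\pi|y|^2/(4L^2)}\,e(-k\cdot y)\,dx\,dy .$$
So for $\ell<L$ we have the following identity, in which $A_a$ acts on $T$ and the convolution acts on $k$:
$$W_{L,\ell}:=A_aI_\ell=I_L*\gamma_b,\qquad a^2=L^2-\ell^2,\quad b^2=\frac1{4\ell^2}-\frac1{4L^2}. \tag{5}$$

If a circle carried mass, the root mean square of $V_L$ on it would be of order $L^{1/2}$. The first lemma shows that the mean of $|V_L|$ is much smaller, so the intensity would be concentrated in few directions.

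**Lemma 1.** *There is $c>0$ such that, for each $r>0$, all $T\in X$, all large $L$ and all $s\in[r/2,2r]$,*
$$\int|V_L(T,s\alpha)|\,d\alpha\le CL^{1/2-c}.$$

*Proof.* If the support of $g$ has diameter at most $H$, then
$$\int|\widehat g(s\alpha)|^2\,d\alpha\le CH\|g\|_2^2. \tag{6}$$
To see this, cut the circle into four arcs, each a graph of slope at most 1 over a coordinate axis. Apply Cauchy–Schwarz in the other coordinate, and then Plancherel along the axis.

In this proof $\lesssim$ allows factors $C(\log L)^C$. Choose $n,N$ with $H:=\lambda^n\asymp L^{4/5}$ and $\lambda^N\asymp L\log L$. Partition $T$ into $N$-supertiles, and let $\Omega$ be the union of the boundedly many that meet the disk $|x|\le L\log L$. The complement of $\Omega$ contributes $O(1)$ to $V_L$.

The set $\Omega$ consists of $\lesssim(L/H)^2$ supertiles $A$ of level $n$. The orientation of $A$ relative to its $N$-supertile is a product of $N-n=O(\log L)$ rotations from a fixed finite set. Rotations commute, so the $A$ fall into $\lesssim1$ translation classes.

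Choose points $x_A\in A$ that correspond under these translations. For $A$ in class $j$, put $g_j(x-x_A)=f(T-x)$ if $x\in A$ is farther than $R_0$ from $\partial A$, and let $g_j$ vanish elsewhere. By locality this does not depend on the choice of $A$ in the class. On $\Omega$,
$$f(T-x)\sqrt{\gamma_L(x)}=\sum_A\sqrt{\gamma_L(x_A)}\,g_{j(A)}(x-x_A)+g(x),$$
where $\|g\|_2\lesssim H/L+H^{-\delta/2}$ by (2) and the bound $|\nabla\sqrt{\gamma_L}|\le CL^{-2}$. By (6), the error $g$ contributes $\lesssim L^{1/2}(L^{-1/5}+L^{-2\delta/5})$ to our integral.

Class $j$ contributes $\widehat g_jQ_j$ to $V_L$, where $Q_j(k)=\sum_{j(A)=j}\sqrt{\gamma_L(x_A)}\,e(-k\cdot x_A)$. Distinct points $x_A$ in a class are at least $H/C$ apart. Also $\int e(s\alpha\cdot x)\,d\alpha=J_0(2\pi s|x|)=O(|x|^{-1/2})$. Hence
$$\int|Q_j(s\alpha)|^2\,d\alpha\lesssim L^{-2}\big((L/H)^2+(L/H)^4H^{-1/2}\big)\lesssim H^{-2}.$$
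By (6), $\int|\widehat g_j(s\alpha)|^2d\alpha\le CH^3$. By Cauchy–Schwarz, the classes together contribute $\lesssim H^{1/2}\asymp L^{2/5}$. Any positive $c<\min(1/10,2\delta/5)$ will do. ∎

The second lemma says that the averaged intensity hardly distinguishes $k$ from $\zeta k$.

**Lemma 2.** *For all $T\in X$, $\ell\ge1$ and $L\ge2\ell$,*
$$\int|W_{L,\ell}(T,\zeta k)-W_{L,\ell}(T,k)|\,dk\le C\big(\log(L/\ell)\big)^{-1/2}.$$

*Proof.* We may suppose $K=L/\ell$ large. Choose $n,M$ with $\lambda^n\asymp\ell K^{1/3}$ and $\lambda^{n+2qM}\asymp\ell K^{2/3}$, so that $M\asymp\log K$. Partition $T$ into "large" supertiles of level $n+2qM$, and these into $n$-supertiles $A$.

In $W_{L,\ell}(T,\cdot)=\int\gamma_a(x)I_\ell(T-x,\cdot)\,dx$, replace $\gamma_a$ by its mean on each large supertile. By (4), the error in $L^1(dk)$ is $O(K^{-1/3})$.

Put $G_A(k)=\int_AI_\ell(T-x,k)\,dx$, so that $\|G_A\|_1\le\operatorname{area}A$. If a congruence $x\mapsto x'$ with rotation part $\zeta$ carries $A$ to $A'$, then
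$$\int|G_{A'}(\zeta k)-G_A(k)|\,dk\le CK^{-\delta/6}\operatorname{area}A .$$
Indeed, if $x\in A$ is farther than $\ell K^{1/6}+R_0$ from $\partial A$, then (3) gives $f(T-x'-\zeta y)=\zeta^mf(T-x-y)$ for $|y|\le\ell K^{1/6}$. By Plancherel, $I_\ell(T-x',\zeta\,\cdot)$ and $I_\ell(T-x,\cdot)$ then differ by $O(e^{-K^{1/3}})$ in $L^1$. The other $x$ are controlled by (2).

It remains to match, injectively and within each large supertile, the $A$ with such rotated copies $A'$, leaving out relative area $O(M^{-1/2})$. By (a) and (b), every $F^{2q}(P_j)$ contains two tiles of the same type with relative rotation $\zeta$. Mark one such pair for each $j$.

The $A$ containing a uniformly random point of the large supertile is specified by $M$ successive choices. Given the earlier choices, each is marked with probability at least some $c_0>0$. So the number $\nu$ of marked choices dominates a binomial variable with parameters $M,c_0$, and $\mathbb E(\nu+1)^{-1/2}\le CM^{-1/2}$.

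Group together the sequences of choices that differ only by exchanges within marked pairs. A group consists of $2^\nu$ supertiles of one type. For some $\alpha$, exactly $\binom\nu l$ of them have orientation $\alpha\zeta^l$. Matching orientation $\alpha\zeta^l$ with $\alpha\zeta^{l+1}$ leaves out the fraction $2^{-\nu}\max_l\binom\nu l\le C(\nu+1)^{-1/2}$. Averaging over the groups completes the proof. ∎

The idea for Theorem 1 is as follows. If a circle carries mass, the local intensity at a point $k$ of that circle is nearly constant along lines in the direction $k$. By Lemma 2 it is also nearly constant in the direction $\zeta k$, and hence in all directions. The concentration found in Lemma 1 then survives averaging over ever larger windows, which contradicts ergodicity.

*Proof of Theorem 1.* Fix $r>0$, and put $d(k)=\big||k|-r\big|$ and $m_r=\sigma\{d=0\}$. Choose $\beta\in(1,\sqrt2)$ with $\frac52(1-\beta^{-2})<c$. For large $R$ set
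$$L_p=R^{\beta^p}\quad(p\ge0),\qquad\psi_p=\max(0,\,1-L_{p-2}\,d)\quad(p\ge2).$$
Let $\kappa\ge0$ be a function of mean 1 on the unit circle, supported within $1/R$ of the point $1$, with Lipschitz constant at most $CR^2$. Write $\hat k=k/|k|$ and put $\varphi_{p,\alpha}(k)=\kappa(\bar\alpha\hat k)\psi_p(k)$. Then
$$\int\varphi_{p,\alpha}\,d\alpha=\psi_p,\qquad\int|\varphi_{p,\alpha}(k)-\varphi_{p,\alpha}(k')|\,d\alpha\le CL_{p-2}|k-k'|. \tag{7}$$
Let $\mathbb E$ denote integration against $d\mu(T)\,d\alpha$, and define
$$Y_p(T,\alpha)=\int\varphi_{p,\alpha}(k)I_{L_p}(T,k)\,dk,\qquad\Psi(y)=\frac y{1+y}.$$
On $[0,\infty)$ the function $\Psi$ is concave, 1-Lipschitz and at most $\sqrt y$. We prove three claims, which together give $\Psi(m_r)=0$.

(i) $\mathbb E\Psi(Y_2)\to0$ as $R\to\infty$.

(ii) For fixed $R$, $\mathbb E|Y_p-m_r|\to0$ as $p\to\infty$.

(iii) $\sup_p\big(\mathbb E\Psi(Y_p)-\mathbb E\Psi(Y_2)\big)\to0$ as $R\to\infty$.

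*Proof of (i).* Write $L=L_2$. The function $\varphi_{2,\alpha}$ is at most $CR$ and is supported in a disk $B_\alpha$ of radius $C/R$ about $r\alpha$. So $\sqrt{Y_2}\le CR^{-1/2}\sup_{B_\alpha}|V_L|$.

Since $\sqrt{\gamma_L(x)}=2\sqrt{\gamma_{2L}(x)}\,e^{-3\pi|x|^2/(8L^2)}$, we have $V_L=2V_{2L}*\gamma_b$ with $b\asymp1/L$. Hence
$$\sup_{B_\alpha}|V_L(T,\cdot)|\le2\int|V_{2L}(T,(r+z)\alpha)|\,\gamma^*(z)\,dz,\qquad\gamma^*(z)=\sup_{|y|\le C/R}\gamma_b(z-y).$$
Here $\int\gamma^*\le C(L/R)^2$. The region $|z|>r/2$ contributes $O(1)$, because $|V_{2L}|\le CL$ and $\gamma^*$ has Gaussian tails. Lemma 1 now gives
$$\mathbb E\sqrt{Y_2}\le C(L/R)^{5/2}L^{-c}+CR^{-1/2}.$$
This tends to $0$, since $L/R=L^{1-\beta^{-2}}$.

*Proof of (ii).* For bounded Lipschitz $\varphi$, we have $\int\varphi I_L\,dk\to\int\varphi\,d\sigma$ in $L^1(\mu)$. Indeed, by (5) the left side is within $O(1/\ell)$ of $A_a\int\varphi I_\ell\,dk$. Let $L\to\infty$, using the mean ergodic theorem and (4), and then let $\ell\to\infty$.

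For $p\ge j$ we have $Y_p\le\int\varphi_{j,\alpha}I_{L_p}\,dk$. As $p\to\infty$ the right side tends to $\int\varphi_{j,\alpha}\,d\sigma$, which equals $\int\psi_j\,d\sigma$ by rotation invariance. These numbers decrease to $m_r$, so $\mathbb E(Y_p-m_r)_+\to0$. By (4), also $\mathbb EY_p=\int\psi_p\,d\sigma+O(L_{p-2}/L_p)\to m_r$. This proves (ii).

*Proof of (iii).* Fix $p\ge2$ and put
$$\ell=L_{p-1},\qquad W=W_{L_p,\ell},\qquad Y=\int\varphi_{p,\alpha}W\,dk,\qquad a^2=L_{p+1}^2-L_p^2 .$$
Then $A_aW=W_{L_{p+1},\ell}$. From (4), (5), (7) and $\psi_{p+1}\le\psi_p$ we get
$$\mathbb E|Y_p-Y|+\mathbb E|Y_{p+1}-A_aY|\le\int(\psi_p-\psi_{p+1})\,d\sigma+CL_{p-2}/\ell. \tag{8}$$

For $y,z\ge0$ we have $(\sqrt y+\sqrt z)^2\le(1+y)(1+z)$, and so
$$\Psi(z)+\Psi'(z)(y-z)-\Psi(y)=\frac{(y-z)^2}{(1+y)(1+z)^2}\le(\sqrt y-\sqrt z)^2 .$$
Take $z=Y$ and $y=U_xY$, and average against $\gamma_a(x)\,dx$. By concavity, $\Psi(A_aY)\le\Psi(Y)+\Psi'(Y)(A_aY-Y)$. Writing $w_k=\sqrt{W(\cdot,k)}\in L^2(\mu)$, we obtain
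$$\begin{aligned}\mathbb E\Psi(A_aY)-\mathbb E\Psi(Y)&\le\int\gamma_a(x)\,\mathbb E\big(U_x\sqrt Y-\sqrt Y\big)^2dx\\&\le\iint\gamma_a(x)\psi_p(k)\,\|U_xw_k-w_k\|^2\,dk\,dx .\end{aligned} \tag{9}$$
The second step is the triangle inequality in $L^2(\varphi_{p,\alpha}\,dk)$.

Since $\zeta\ne\pm1$, we can write $x=s\hat k+t\zeta\hat k$ with $s,t$ real and $|s|,|t|\le C|x|$. Then
$$\|U_xw_k-w_k\|\le\|U_{s\hat k}w_k-w_k\|+\|U_{t\zeta\hat k}w_{\zeta k}-w_{\zeta k}\|+2\|w_{\zeta k}-w_k\|. \tag{10}$$
By Lemma 2 and $(\sqrt y-\sqrt z)^2\le|y-z|$, the last term contributes at most $C(\log(L_p/\ell))^{-1/2}$ to (9).

For the first term, note that $w_k(T)$ is the norm of $y\mapsto V_\ell(T-y,k)$ in $L^2$ of a Gaussian probability measure. That norm is unchanged by a phase factor, so
$$\begin{aligned}\|U_{s\hat k}w_k-w_k\|^2&\le\|(U_{s\hat k}-e(sr))V_\ell(\cdot,k)\|^2\\&=\int|e(s(\hat k\cdot\xi-r))-1|^2\,\gamma_{1/(2\ell)}(\xi-k)\,d\sigma(\xi).\end{aligned}$$
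The identity $|\xi-k|^2=(|\xi|-|k|)^2+2|k|(|\xi|-\hat k\cdot\xi)$ shows that $|\hat k\cdot\xi-r|\le d(\xi)+C|\xi-k|^2$ for $k$ in the support of $\psi_p$. Thus
$$|e(s(\hat k\cdot\xi-r))-1|^2\le C\min(1,|x|^2d(\xi)^2)+C|x|^2|\xi-k|^4 .$$
Integrate in $k$ and $x$, using $\psi_p*\gamma_{1/(2\ell)}\le\psi_p+CL_{p-2}/\ell$. The first term of (10) contributes to (9) at most
$$C\int\psi_p\min(1,L_{p+1}^2d^2)\,d\sigma+CL_{p-2}/\ell+CL_{p+1}^2/\ell^4 .$$
So does the second, since $\psi_p$ is radial. Together with (8), this gives
$$\begin{aligned}\mathbb E\Psi(Y_{p+1})-\mathbb E\Psi(Y_p)\le{}&C\int\Big(\psi_p-\psi_{p+1}+\psi_p\min(1,L_{p+1}^2d^2)\Big)d\sigma\\&+C\Big(\frac{L_{p-2}}{L_{p-1}}+\frac{L_{p+1}^2}{L_{p-1}^4}+\Big(\log\frac{L_p}{L_{p-1}}\Big)^{-1/2}\Big).\end{aligned}$$

Sum over $p\ge2$. Because $1<\beta^2<2$, the second line sums to $O((\log R)^{-1/2})$. The integrands in the first line are nonnegative and vanish unless $0<d<1/R$. Their sum is bounded independently of $R$, for the following reasons. The differences telescope. The terms with $L_{p+1}d<1$ are dominated by a geometric series. At most three values of $p$ satisfy $L_{p-2}d<1\le L_{p+1}d$. So the first line sums to at most $C\sigma\{0<d<1/R\}$, which tends to $0$. This proves (iii), and $m_r=0$.

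Finally, let $B\subset\mathbb R^2\setminus\{0\}$ have finite length. By rotation invariance, $\sigma(B)=\iint1_B(\alpha k)\,d\alpha\,d\sigma(k)$. The inner integral is positive for only countably many values of $|k|$, and the corresponding circles have no mass. ∎

From now on the rule is the pinwheel. Theorem 2 rests on a geometric fact: two triangles in rational relative position, subdivided repeatedly, come to agree almost everywhere on their intersection.

By a *triangle* we mean a set $\Delta=hP$, where $h(z)=az+b$ or $h(z)=a\bar z+b$. The map $h$ is determined by $\Delta$. The *sign* $\chi(\Delta)$ is $+1$ in the first case and $-1$ in the second. The *children* of $\Delta$ are the triangles $hh_jP$. Children 2 and 3 keep the sign and the other three reverse it. The *descendants* of $\Delta$ are the triangles $hh_wP$, where $h_w=h_{w_1}\circ\dots\circ h_{w_n}$ for a word $w$.

**Lemma 3.** *Let $g$ be an isometry preserving $\mathbb Z[i]$, and suppose the interiors of $P$ and $gP$ meet. Then $P$ and $gP$ have a common descendant.*

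*Proof.* The triangle $gP$ is one of the four triangular halves of a $1\times2$ lattice rectangle. That rectangle contains one of the two unit squares of $[0,2]\times[0,1]$, and seven rectangles do so. This leaves 28 candidates for $g$. One is the identity. The three maps $2+i-z$, $1+i-z$ and $i\bar z$ are excluded, since they put $gP$ on the other side of the line through the hypotenuse of $P$.

The remaining 24 are the sixteen maps below and their inverses. The eight starred maps are involutions. In each row $h_w=g\circ h_{w'}$, which proves the claim for $g$ and for $g^{-1}$. The last column gives the common value at $z$, with $y=\bar z/\omega$.

| $g(z)$ | $w$ | $w'$ | value |
|---|---|---|---|
| $1+z$ | 4 | 1 | $1+y$ |
| $2+iz$ | 5 | 1 | $2+iy$ |
| $2-i+iz$ | 5 | 4 | $2+iy$ |
| $3+i-z$ ∗ | 34 | 21 | $(3-i+y)/\omega$ |
| $1+iz$ | 2521 | 1114 | $(24+2i+iz)/25$ |
| $1-i+iz$ | 2521 | 4114 | $(24+2i+iz)/25$ |
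| $1-\bar z$ ∗ | 114 | 121 | $(1+y)/5$ |
| $2-\bar z$ ∗ | 114 | 421 | $(1+y)/5$ |
| $3-\bar z$ ∗ | 414 | 421 | $(6+y)/5$ |
| $i+\bar z$ ∗ | 514 | 521 | $(10+i+iy)/5$ |
| $1+i+\bar z$ | 551 | 134 | $(8+4i+y)/5$ |
| $1+i-i\bar z$ ∗ | 134 | 151 | $(3+i+\bar y)/5$ |
| $1+2i-i\bar z$ | 114 | 521 | $(1+y)/5$ |
| $2+2i-i\bar z$ ∗ | 414 | 521 | $(6+y)/5$ |
| $1-i+i\bar z$ ∗ | 551 | 534 | $(8+4i+y)/5$ |
| $-i+i\bar z$ | 1245 | 2431 | $(11+2i-i\bar z)/25$ |

Each row follows directly from (1). For checking, note that $h_4=1+h_1$ and $h_5=2+ih_1$, and that $5h_{1j}(z)$, for $j=1,\dots,5$, equals
$$z,\qquad4-\bar z,\qquad2+i+\bar z,\qquad2+i+z,\qquad4+2i-iz.\qquad∎$$

Call a triangle *rational* if $b\in\mathbb Z[i][1/5]$ and $a=i^l\omega^{-u}\bar\omega^{-v}$ with $l,u,v\in\mathbb Z$. The corresponding maps $h$ form a group containing the $h_j$. Since $\omega$ and $\bar\omega$ are nonassociated Gaussian primes, $u=u(\Delta)$ and $v=v(\Delta)$ are well defined. For the same reason $\theta=\arg\bar\omega$ is an irrational multiple of $\pi$. Passing to a child increases $u$ by one if $\chi(\Delta)=1$, and increases $v$ by one otherwise.

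An *overlap* is a pair $(\Delta,\Delta')=(hP,h'P)$ of rational triangles of equal size whose interiors meet. Its *position* is the isometry $h^{-1}h'$, and its *twist* is $D=u(\Delta)-u(\Delta')$. Its descendants are the overlaps formed by a descendant of $\Delta$ and a descendant of $\Delta'$. In one generation the twist changes by $(\chi(\Delta)-\chi(\Delta'))/2$.

Call the overlap *settled* if the lattices $h(\mathbb Z[i])$ and $h'(\mathbb Z[i])$ have a common point. Since $h_j(\mathbb Z[i])=\omega^{-1}\mathbb Z[i]$, the lattice of a child contains that of its parent. So descendants of a settled overlap are settled. We need two further observations.

(A) For almost every $x\in\Delta\cap\Delta'$, the descendant overlaps containing $x$ are eventually settled. Indeed, both signs occur infinitely often among the descendants of $\Delta$ containing $x$, so $u,v\to\infty$. Their lattices $h(0)+\omega^{-u}\bar\omega^{-v}\mathbb Z[i]$ therefore eventually contain $h'(0)$.

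(B) Settled overlaps of a given twist $D$ have only finitely many positions, and if $D=0$ these preserve $\mathbb Z[i]$. Indeed, the coefficient of the position is a power of $i$ times $(\omega/\bar\omega)^{\pm D}$, and the position maps some Gaussian integer to a Gaussian integer. Its translation part thus lies in $5^{-|D|}\mathbb Z[i]$, and is bounded because the triangles meet.

**Lemma 4.** *The two triangles of any overlap have a common descendant.*

*Proof.* Suppose $(\Delta,\Delta')$ is a counterexample. By (A) we may assume it settled. By (B) and Lemma 3, neither it nor any descendant has twist $0$. The twist changes by at most one at each step, so we may assume that it is always positive.

Let $\Gamma$ be the nonempty compact set with $\Gamma=h_2\Gamma\cup h_3\Gamma$, and put $\Gamma(hP)=h\Gamma$. Choose a descendant $\Delta_*$ of $\Delta$ that has sign $-1$ and is contained in $\Delta'$.

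Any $x\in\Gamma(\Delta_*)$ is the intersection of a chain of successive descendants $\Delta_n$ of $\Delta_*$, all of sign $-1$. Along this chain $u(\Delta_n)=u(\Delta_*)$. By König's lemma there is a chain of successive descendants $\Delta_n'$ of $\Delta'$ such that every $(\Delta_n,\Delta'_n)$ is an overlap. Then $u(\Delta'_n)<u(\Delta_*)$ for all $n$, so $\Delta'_n$ has sign $-1$ for all large $n$. Hence $x\in\Gamma(\Delta'')$ for some descendant $\Delta''$ of $\Delta'$ with sign $-1$ and $u(\Delta'')<u(\Delta_*)$.

There are countably many such $\Delta''$. By Baire's theorem, one of the sets $\Gamma(\Delta'')$ contains $\Gamma(\Delta_{**})$, where $\Delta_{**}$ is smaller than $\Delta''$ and descends from $\Delta_*$ through children 2 and 3. Write $\Delta''=h''P$ and $\Delta_{**}=h_{**}P$. Then $(h'')^{-1}h_{**}$ maps $\Gamma$ into itself, and has the form
$$z\mapsto\rho\,\omega^{-j}z+b,\qquad j\ge1,\qquad\rho=i^l(\omega/\bar\omega)^{u(\Delta_*)-u(\Delta'')}.$$
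Here $|\rho|=1$ and $\rho$ is not a root of unity. We show that no such map exists.

Since $h_2+h_3$ is the constant $1+4/\omega$, we have $\Gamma=1+4/\omega-\Gamma$. It follows that $h_2\Gamma=h_3\Gamma+t$ with $t=(-3+i)/(5\omega)\neq0$. Therefore $\Gamma-\Gamma=t\Sigma$, where
$$\Sigma=\Big\{\sum_{n\ge0}\epsilon_n\omega^{-n}:\epsilon_n\in\{0,\pm1\}\Big\}.$$
Thus $\rho\,\omega^{-j}\Sigma\subset\Sigma$, and so $\rho^N\omega^{-jN}\in\Sigma$ for all $N\ge0$.

A sum whose first nonzero digit is $\epsilon_n$ has modulus at least $\lambda^{-n}(1-\frac1{\lambda-1})>\lambda^{-n-3}$. For $\rho^N\omega^{-jN}$ this forces $n\ge jN-2$, whence $\rho^N\in\omega^2\Sigma$. The compact set $\omega^2\Sigma$ therefore contains the unit circle.

But $\Sigma$ is totally disconnected. The linear functional $\operatorname{Re}z-\frac34\operatorname{Im}z$ has norm $\frac54$, and takes the values $1,\frac14,0$ at $1,\omega^{-1},\omega^{-2}$. On $\omega^{-1}\Sigma$ its modulus is at most
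$$\tfrac14+\tfrac54\sum_{n\ge3}5^{-n/2}<0.46 .$$
So the three pieces $\epsilon_0+\omega^{-1}\Sigma$ of $\Sigma$ are disjoint. By iteration, $\Sigma$ is a finite disjoint union of arbitrarily small compact sets. This is a contradiction. ∎

There are infinitely many positions, so Lemma 4 gives no uniform bound on the number of generations needed. We must also show that the twist does not escape to infinity.

**Lemma 5.** *For any overlap $(\Delta,\Delta')$, almost every point of $\Delta\cap\Delta'$ lies in the interior of a common descendant.*

*Proof.* Up to a null set, $\Delta\cap\Delta'$ is a union of descendants of $\Delta$. Fix one of them, $\Delta_0$, and choose $x$ uniformly in it. Let $\Delta_n$ be the $n$th descendant of $\Delta_0$ containing $x$. Let $\Delta'_n$ be the descendant of $\Delta'$ of the same size containing $x$, and let $D_n$ be their twist. We claim that
$$\mathcal M_n=\lim_{N\to\infty}\mathbb E(D_N\mid\Delta_n)\quad\text{exists, and}\quad|\mathcal M_n-D_n|\le C. \tag{11}$$

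The mean sign of the children of a triangle of sign $\chi$ is $-\chi/5$. So the mean increase of $u$ over $t$ generations is
$$\frac t2+\frac\chi2\sum_{j<t}(-1/5)^j. \tag{12}$$
Thus $\mathbb E(u(\Delta_N)\mid\Delta_n)-(N-n)/2$ has a limit within $1$ of $u(\Delta_n)$.

For the other triangle, let $\tau$ be the least $t\ge0$ with $\Delta'_{n+t}\subset\Delta_n$. If $\tau>t$, then $x$ is within $\operatorname{diam}\Delta'_{n+t}$ of $\partial\Delta_n$. Hence $\mathbb P(\tau>t\mid\Delta_n)\le C\lambda^{-t}$. The triangles $\Delta'_{n+\tau}$ partition $\Delta_n$ up to a null set. By (12), on each of them the mean of $u(\Delta'_N)-u(\Delta'_n)-(N-n)/2$ converges as $N\to\infty$, and it is bounded in modulus by $\tau+1$. By dominated convergence, $\mathbb E(u(\Delta'_N)\mid\Delta_n)-(N-n)/2$ has a limit within $C$ of $\mathbb E(u(\Delta'_n)\mid\Delta_n)$.

Finally, $u(\Delta'_n)$ varies by at most $C$ as $x$ ranges over $\Delta_n$. Indeed, modulo $\pi/2$ the sides of a rational triangle have directions $(u-v)\theta$ and $(u-v+\chi)\theta$. So two rational triangles of equal size that share a boundary segment have values of $u$ differing by at most 1. Boundedly many of the possible $\Delta'_n$ overlap $\Delta_n$, and they are connected to one another through shared segments. This proves (11).

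Thus $\mathcal M_n$ is a martingale with bounded increments. Almost surely such a martingale either converges to a finite limit, or has upper limit $+\infty$ and lower limit $-\infty$ [7, Theorem 4.3.1]. In either case $D_n$ takes some value infinitely often. By (A) and (B), some position then recurs infinitely often among the overlaps $(\Delta_n,\Delta'_n)$.

By Lemma 4, at those times a fixed positive fraction of $\Delta_n$ is covered by the union $O$ of the interiors of common descendants. So $\limsup\mathbb P(x\in O\mid\Delta_n)>0$ almost surely. By martingale convergence this conditional probability tends to $1_O(x)$. Hence $x\in O$ almost surely. ∎

We now return to infinite tilings. For the pinwheel, $F$ is a homeomorphism of $X$ [15]. It satisfies $F(T-x)=F(T)-\lambda x$, so it preserves $\mu$ by unique ergodicity. The triangles of $\lambda^nF^{-n}T$ give canonical nested partitions of $T$ into $n$-supertiles. By translation invariance,
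$$\mu\{T:\text{the disk }|x|\le t\text{ lies in no single }n\text{-supertile}\}\le Ct\lambda^{-n}. \tag{13}$$

Let $a_n(T)$ be the coefficient $a$ of the $n$-supertile containing the origin, so that $|a_n|=\lambda^n$. Let $\Lambda_n(T)=\lambda^{-2n}a_n(T)\mathbb Z[i]$. This square lattice, of mesh $\lambda^{-n}$, is dual to $a_n\mathbb Z[i]$. The next lemma says that a window containing many $n$-supertiles scatters like a crystal with reciprocal lattice $\Lambda_n(T)$.

**Lemma 6.** *There is an absolute constant $C$ such that, for each $K\ge1$, all sufficiently large $n$, and $L=K\lambda^n$,*
$$\iint\operatorname{dist}(k,\Lambda_n(T))^2\,I_L(T,k)\,dk\,d\mu(T)\le CL^{-2}.$$

*Proof.* Let $y_n$ be either $a_n$ or $ia_n$. We first show that
$$\iint\gamma_L(x)\,|f(T-x-y_n(T))-f(T-x)|^2\,dx\,d\mu(T)\to0\qquad(n\to\infty). \tag{14}$$
Replacing $T$ by $F^nT$ and $x$ by $\lambda^nx$ turns the integral into
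$$\iint\gamma_K(x)\,\big|f(F^n(T-x-y_0(T)))-f(F^n(T-x))\big|^2\,dx\,d\mu(T).$$

By (13), for almost every $T$ any two tiles lie in a common supertile. In coordinates in which the tile at the origin is $P$, all tiles of $T$ and of $T-y_0(T)$ are then rational. By Lemma 5, almost every $x$ is interior to a common descendant of a tile from each. For such $x$ and large $n$, the two tilings in the integrand agree on the disk of radius $R_0$, and the integrand vanishes. Dominated convergence gives (14).

By Plancherel, $\int|e(k\cdot y_n)-1|^2I_L(T,k)\,dk$ is the squared $L^2$ distance between $f(T-x)\sqrt{\gamma_L(x)}$ and its translate by $y_n$. Its mean over $T$ is at most twice the integral in (14), plus
$$2\|\sqrt{\gamma_L(\cdot+y_n)}-\sqrt{\gamma_L}\|_2^2\le CK^{-2}.$$
The lemma follows, because
$$\operatorname{dist}(k,\Lambda_n)^2\le\lambda^{-2n}\big(|e(k\cdot a_n)-1|^2+|e(k\cdot ia_n)-1|^2\big).\qquad∎$$

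*Proof of Theorem 2.* Fix an integer $M\ge1$ and put $K=\lambda^M$. Take $n_0\geq0$ so large that Lemma 6 holds for $n\ge n_0$, and set $n_j=n_0+jM$ and $L_j=K\lambda^{n_j}$. Below, the constants $C$ do not depend on $M$ or $j$.

Let $(T_j,k_j)$ have the probability law $\|f\|^{-2}I_{L_j}(T,k)\,d\mu\,dk$. By (5), translating $T_j$ by an independent Gaussian vector of scale at most $L_{j+1}$ produces the same law as perturbing the frequency in $(T_{j+1},k_{j+1})$ by an independent Gaussian vector of scale at most $1/L_j$. Gluing along these common laws, we realize all the pairs on one probability space, with
$$T_{j+1}=T_j+x_j,\qquad\mathbb E|x_j|\le CL_{j+1},\qquad\mathbb E|k_{j+1}-k_j|\le C/L_j,$$
and with $x_j$ independent of $T_j$. By (4), the law of $T_j$ is at most $C\mu$. The $k_j$ converge in mean to a limit $k_\infty$, whose law is $\sigma/\|f\|^2$, again by (4).

Put $\Lambda^j=\Lambda_{n_j}(T_j)$ and let $z_j$ be a point of $\Lambda^j$ nearest to $k_j$. Lemma 6 gives $\mathbb E|z_j-k_j|\le C/L_j$, and so
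$$\mathbb E|z_{j+1}-z_j|\le C/L_j,\qquad\mathbb E|k_\infty-z_j|\le C/L_j. \tag{15}$$

Passing to a child turns the lattice of a triangle by $\pm\theta$. Suppose $0$ and $-x_j$ lie in one supertile of $T_j$ of level $n_j+2M+t$. Then
$$\Lambda^{j+1}=K^{-1}e^{im_j\theta}\Lambda^j\qquad\text{for an integer }m_j\text{ with }|m_j|\le3M+2t.$$
By (13), the supposition fails with probability at most $C\lambda^{-t}$. So $m_j$ is defined almost surely, and
$$\mathbb E|m_j|\le CM. \tag{16}$$

Fix $\varepsilon>0$. By (15), (16) and Markov's inequality, for each $N\ge1$ the following hold together with probability at least $1-\varepsilon$:
$$|z_0|\le B,\qquad\sum_{j<N}\Big(\frac{|m_j|}M+L_j|z_{j+1}-z_j|\Big)\le C_\varepsilon N,\qquad|k_\infty-z_N|\le\frac{C_\varepsilon}{L_N}. \tag{17}$$
Here $B$ does not depend on $N$, and $C_\varepsilon$ depends on neither $N$ nor $M$.

We count the values of $|z_N|$ allowed by (17). Rotating all the lattices and points together does not change $|z_N|$, so we may take $\Lambda^0=\lambda^{-n_0}\mathbb Z[i]$. There is then a finite number $B'$ of choices for $z_0$, and the $m_j$ determine all the lattices. Give a sequence $(m_0,z_1,\dots,m_{N-1},z_N)$ the weight
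$$\prod_{j<N}\exp\big(-|m_j|/M-L_j|z_{j+1}-z_j|\big).$$
Since $\Lambda^{j+1}$ has mesh $1/L_j$, the $j$th factor summed over $m_j$ and $z_{j+1}$ is at most $CM$, whatever the earlier terms. For each $z_0$ the total weight is therefore at most $(CM)^N$. Each sequence allowed by (17) has weight at least $e^{-C_\varepsilon N}$. So there are at most $B'(C'_\varepsilon M)^N$ allowed values, with $C'_\varepsilon=Ce^{C_\varepsilon}$.

Thus, with probability at least $1-\varepsilon$, the number $|k_\infty|$ lies in a nonrandom union of at most $B'(C'_\varepsilon M)^N$ intervals of length $2C_\varepsilon\lambda^{-MN}$. Let $Z_{\varepsilon,M}$ be the set of points lying in these unions for infinitely many $N$. Then
$$\mathbb P(|k_\infty|\in Z_{\varepsilon,M})\ge1-\varepsilon,\qquad\dim_HZ_{\varepsilon,M}\le\frac{\log(C'_\varepsilon M)}{M\log\lambda}.$$

The law of $k_\infty$ does not depend on $M$, and the dimension bound tends to $0$ as $M\to\infty$. So $Z_\varepsilon=\limsup_MZ_{\varepsilon,M}$ has dimension zero and probability at least $1-\varepsilon$. The union of the $Z_\varepsilon$ over $\varepsilon=\frac12,\frac13,\dots$ has dimension zero and carries the radial part of $\sigma$. Taking the union over our countable family of functions $f$ gives $Z$. ∎

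We end with the origins of the methods and the limits of the results. Identity (5) is the familiar relation between Gaussian smoothings of a Wigner function, and (6) is a simple case of the trace estimate of Agmon and Hörmander [2]. Summing squared distances between square roots of densities, as in (9), is modeled on Kakutani's criterion for product measures [12]. The final count is of the Erdős–Kahane kind, which Bufetov and Solomyak [6] applied to substitution spectra. The role of square lattices and powers of 5 in the pinwheel was observed in [3, 11].

The idea of following overlaps until they coincide is taken from Solomyak [18]. In his setting there are finitely many overlaps up to translation, and coincidence yields pure point spectrum. The pinwheel has infinitely many, and Lemmas 4 and 5 take the place of finiteness. The resulting approximate periods change direction from one scale to the next, and yield singular continuous spectrum. The renormalization criterion of Baake, Gähler and Mañibo [4] for the absence of absolutely continuous diffraction also concerns finitely many prototiles up to translation.

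Radin's construction of matching rules has since been extended to large classes of inflation rules [10, 19]. We use only his original version, whose metric conjugacy transfers the spectrum. Theorem 2 depends on the table in Lemma 3, and we do not claim singularity for other rules satisfying (a) and (b). Nor do we give a rate at which the mass of a thin annulus tends to zero.
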